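\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\dK}{\overrightarrow{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Random walks and immersions of complete digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gir\~ao and Letzter showed that, for some very large constant $\alpha$, Eulerian digraphs of minimum out-degree $\alpha t$ immerse the complete digraph on $t$ vertices. We prove that minimum out-degree $2.14t$ suffices for large $t$, and that $(1+10^{-6})t$ does not. Both bounds also hold for immersions of $K_t$ in undirected graphs. There, the first improves the bound $7t+7$ of Gauthier, Le and Wollan, and the second answers a question of Dvo\v{r}\'ak and Yepremyan in the negative.
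\end{abstract}

\maketitle

\section{Introduction}

How large must the minimum degree of a graph be to force a clique on $t$ vertices, in one of the usual weak senses of containment? For minors and subdivisions the answer is superlinear in $t$. For immersions it is linear, and the problem is to find the constant. Here a (di)graph $G$ \emph{immerses} a (di)graph $H$ if the vertices of $H$ can be placed at distinct vertices of $G$, called \emph{terminals}, so that the edges of $H$ are realised by pairwise edge-disjoint (directed) paths between the corresponding terminals.

The first linear bound is due to DeVos, Dvo\v{r}\'ak, Fox, McDonald, Mohar and Scheide \cite{DDFMMS}: minimum degree $200t$ forces an immersion of $K_t$. Dvo\v{r}\'ak and Yepremyan \cite{DY} lowered this to $11t+7$, and Gauthier, Le and Wollan \cite{GLW} lowered it to $7t+7$. The latter authors also proved that chromatic number $3.54t+4$ is enough; Lescure and Meyniel \cite{LM} and Abu-Khzam and Langston \cite{AL} conjectured that chromatic number $t$ is. In the other direction, an example of Seymour and its generalisations \cite{CH,DDFMMS} show that minimum degree $t-1$ is insufficient for $t\ge 8$. Dvo\v{r}\'ak and Yepremyan \cite[Problem 2]{DY} asked whether minimum degree $t$ always suffices. Liu, Wang and Yang \cite{LWY} proved this asymptotically for graphs that exclude a fixed bipartite subgraph.

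For general digraphs, no bound on the in- and out-degrees forces an immersion of the complete digraph $\dK_t$, even for $t=3$ (see \cite{DMMS}). The situation changes for \emph{Eulerian} digraphs, in which each vertex has equal in- and out-degree. DeVos, McDonald, Mohar and Scheide \cite{DMMS} proved that here minimum out-degree $t(t-1)$ suffices, and that $t-1$ suffices when $t\le4$. Gir\~ao and Letzter \cite{GL} obtained the linear bound $\alpha t$ using sublinear expanders. Their proof gives $\alpha=10^{13}\beta^8$ for an unspecified constant $\beta\ge100$, and we know of no later improvement.

Our main theorem comes within a factor of about $2.14$ of the trivial lower bound $t-1$.

\begin{theorem}\label{thm:main}
For all sufficiently large $t$, every simple Eulerian digraph with minimum out-degree at least $2.14t$ immerses $\dK_t$.
\end{theorem}

Together with the quadratic bound of \cite{DMMS}, this shows that $2.14t+O(1)$ suffices for all $t$. The method also applies to undirected graphs, where it improves both bounds of \cite{GLW} for large $t$.

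\begin{theorem}\label{thm:undirected}
For all sufficiently large $t$, every simple graph with minimum degree at least $2.14t$ immerses $K_t$. In particular, so does every graph with chromatic number at least $2.14t+1$.
\end{theorem}

Finally, we show that the trivial lower bound is not asymptotically correct in either setting. In particular, the question of Dvo\v{r}\'ak and Yepremyan has a negative answer.

\begin{theorem}\label{thm:lower}
For all sufficiently large $t$, there is a simple Eulerian digraph with minimum out-degree at least $(1+10^{-6})t$ that does not immerse $\dK_t$, and a simple graph with minimum degree at least $(1+10^{-6})t$ that does not immerse $K_t$.
\end{theorem}

\subsection{Overview of the proof}

We may assume that the digraph is $d$-regular. Observe the random walk on it only when it visits a set $W$. In Section~\ref{sec:mixing}, a trace computation shows that this induced walk mixes very quickly when $W$ is a suitable in-neighbourhood. This replaces the expanders of \cite{GL}. The induced walk describes a fractional immersion of a weighted digraph on $W$. In Section~\ref{sec:splitting} we make this immersion integral, by a random splitting process under which the induced walk is a martingale. The result is a dense, quickly mixing multi-digraph on $d$ vertices. In Section~\ref{sec:clique} we immerse a complete digraph in it, using linear programming duality, regularity and hypergraph matchings. Section~\ref{sec:proofs} combines these steps. Section~\ref{sec:lower}, which can be read independently, proves Theorem~\ref{thm:lower}.

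\section{Preliminary lemmas}\label{sec:prelims}

A simple digraph has no loops and no parallel edges, but may contain both $xy$ and $yx$. Multi-digraphs may have loops and parallel edges. An edge $e$ has tail $e^-$ and head $e^+$. To \emph{split off} edges $xy$ and $yz$ is to replace them by an edge $xz$. Whatever is immersed in the resulting (di)graph is immersed in the original one.

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $\|\cdot\|_F$ for the Frobenius norm. The all-ones vector is $\one$, the indicator vector of a vertex $x$ is $\one_x$, and $\Pi$ is the orthogonal projection onto the span of $\one$. For a matrix $A$, put $A(X,Y)=\sum_{x\in X,y\in Y}A_{xy}$. Asymptotic notation refers to sequences of objects, whose index we suppress.

Two known lemmas reduce our problems to the (almost) regular case.

\begin{lemma}[{\cite[Section 4]{DMMS}}]\label{lem:regular}
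For every integer $d\ge1$, every simple Eulerian digraph with minimum out-degree at least $d$ immerses a simple digraph whose in- and out-degrees all equal $d$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 13]{DY}}]\label{lem:even}
Let $d\ge 2t+12$ be even, and let $G$ be a simple graph with minimum degree at least $d+6$ that does not immerse $K_t$. Then $G$ immerses a non-empty simple graph in which all degrees are even and $\sum_v\max\{0,d-\deg(v)\}<d$.
\end{lemma}

We also use three standard tools. The first is Szemer\'edi's regularity lemma \cite{Sz}, in its form for bounded matrices that need not be symmetric (see \cite{AS} for digraphs).

\begin{lemma}\label{lem:regularity}
For all $\eps,\Lambda>0$ there is $k_1$ with the following property. If $N\ge k_1$ and $A\in[0,\Lambda]^{N\times N}$, then $[N]$ has a partition $V_1,\dots,V_k$ with $1/\eps\le k\le k_1$ and part sizes differing by at most one, such that all but $\eps k^2$ ordered pairs $(i,j)$ are \emph{$\eps$-regular}. This means that, with $\delta_{ij}=A(V_i,V_j)/(|V_i||V_j|)$,
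\[
\big|A(X,Y)-\delta_{ij}|X||Y|\big|\le\eps|V_i||V_j|\quad\text{for all }X\subseteq V_i,\ Y\subseteq V_j.
\]
\end{lemma}

A \emph{fractional matching} of a hypergraph is a non-negative weighting of its edges in which the edges at each vertex have total weight at most $1$.

\begin{theorem}[Kahn \cite{Kahn}]\label{thm:kahn}
For all $r$ and $\eta>0$ there is $\delta>0$ with the following property. Suppose that a hypergraph with edges of size at most $r$ has a fractional matching of total weight $w$, in which the edges containing any two given vertices have total weight at most $\delta$. Then it has a matching of size at least $(1-\eta)w$.
\end{theorem}

\begin{theorem}[{see \cite[Theorem 4.1.1]{Tropp}}]\label{thm:tropp}
Let $B_j$ be finitely many real $n_1\times n_2$ matrices, and let $\eps_j$ be independent uniformly random signs. If $\|\sum_jB_jB_j^T\|\le v$ and $\|\sum_jB_j^TB_j\|\le v$, then $\E\|\sum_j\eps_jB_j\|\le\sqrt{2v\ln(n_1+n_2)}$.
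\end{theorem}

The last lemma shows that it is enough to immerse an almost complete (di)graph.

\begin{lemma}\label{lem:clean}
A simple (di)graph on $n$ vertices with at most $\delta^2n^2$ non-edges immerses a complete (di)graph on at least $(1-4\delta)n-1$ vertices.
\end{lemma}

\begin{proof}
Delete the at most $2\delta n$ vertices that lie in more than $\delta n$ non-edges, and reserve a set $Z$ of $\lfloor2\delta n\rfloor+1$ further vertices. For each non-edge $xy$ among the remaining vertices in turn, choose $z\in Z$ such that $xz$ and $zy$ are edges not used so far. This is possible: only non-edges containing $x$ or $y$ can rule out a choice of $z$, and each rules out at most one.
\end{proof}

\section{Mixing sets}\label{sec:mixing}

A \emph{network} is a pair $(D,W)$, where $D$ is a multi-digraph, $W\subseteq V(D)$, and every vertex outside $W$ has equal in- and out-degree and has a directed path to $W$. Each $f\in\R^W$ then has a unique \emph{harmonic extension} $u\in\R^{V(D)}$. It agrees with $f$ on $W$ and satisfies $d^+(s)u(s)=\sum_{e^-=s}u(e^+)$ for $s\notin W$. Explicitly, $u(s)$ is the expected value of $f$ at the first vertex of $W$ visited by the random walk from $s$. The \emph{return matrix} $R\in\R^{W\times W}$ is defined by
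\[
(Rf)(x)=\sum_{e^-=x}u(e^+).
\]
It is non-negative, and its row sums are the out-degrees of the vertices of $W$. Its column sums are their in-degrees, because
\[
\sum_{x\in W}(Rf)(x)=\sum_vd^-(v)u(v)-\sum_{s\notin W}d^+(s)u(s)=\sum_{y\in W}d^-(y)f(y).
\]

We call a sequence of non-negative $N\times N$ matrices $Q$, with $N\to\infty$, \emph{mixing} if it has the following properties.
\begin{itemize}
\item[(M1)] $\|Q\one-\one\|_1+\|Q^T\one-\one\|_1=o(N)$.
\item[(M2)] $\|Q\|_F=O(1)$.
\item[(M3)] There is a positive semidefinite matrix $\Gamma$ with $\tr\Gamma\le1.001$ such that, uniformly over $a,b,f\in[-1,1]^N$ with $a\perp\one$,
\[
2\ip{a+b}{Qf}\le a^T\Gamma a+\|b\|^2+\|f\|^2+o(N).
\]
\end{itemize}
These properties survive multiplication of $Q$ by $1+o(1)$. As we shall see, (M3) is a robust way of saying that the singular values of $Q-\Pi$ satisfy $\sum\sigma^2/(1-\sigma^2)\le1.001$.

\subsection{Choosing a neighbourhood}

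The next lemma is a relative of Foster's theorem \cite{Foster} on the sum of the effective resistances of the edges of a graph.

\begin{lemma}\label{lem:foster}
Let $P$ be a doubly stochastic $n\times n$ matrix with $\|P\|_F^2\le n/d+1$, and put $C_v=\{x:P_{xv}\ge1/d\}$. There are positive semidefinite matrices $\Gamma_v\in\R^{C_v\times C_v}$ with $\sum_v\tr\Gamma_v\le n$ such that
\begin{equation}\label{eq:foster}
\ip{a}{Pu}^2\le a^T\Gamma_va\cdot\big(\|u\|^2-\|Pu\|^2\big)
\end{equation}
for every $v$, every $u\in\R^n$, and every $a\perp\one$ supported on $C_v$.
\end{lemma}

\begin{proof}
Take a singular value decomposition $P=\sum_{i=1}^n\sigma_i\varphi_i\psi_i^T$. The largest singular value is $1$. As $P$ is doubly stochastic,
\[
\sum_v\sum_xP_{xv}\big(\varphi_i(x)-(P^T\varphi_i)(v)\big)^2=\|\varphi_i\|^2-\|P^T\varphi_i\|^2=1-\sigma_i^2.
\]
Define $\varphi_{i,v}\in\R^{C_v}$ by $\varphi_{i,v}(x)=\varphi_i(x)-(P^T\varphi_i)(v)$. Then $\sum_v\|\varphi_{i,v}\|^2\le d(1-\sigma_i^2)$, so $\varphi_{i,v}=0$ whenever $\sigma_i=1$. Set
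\[
\Gamma_v=\sum_{i:\,\sigma_i<1}\frac{\sigma_i^2}{1-\sigma_i^2}\,\varphi_{i,v}\varphi_{i,v}^T.
\]
We have $\sum_v\tr\Gamma_v\le d\sum_{\sigma_i<1}\sigma_i^2\le d(\|P\|_F^2-1)\le n$. For $a$ as in the statement, $\ip a{\varphi_i}=\ip a{\varphi_{i,v}}$. Hence $\ip a{Pu}=\sum_{\sigma_i<1}\sigma_i\ip a{\varphi_{i,v}}\ip{\psi_i}u$. Since $\|u\|^2-\|Pu\|^2=\sum_i(1-\sigma_i^2)\ip{\psi_i}u^2$, the Cauchy--Schwarz inequality gives \eqref{eq:foster}.
\end{proof}

We apply the lemma as follows. Let $W\subseteq C_v$, and let $\Gamma$ and $y$ be the restrictions of $\Gamma_v$ and $Pu$ to $W$. By \eqref{eq:foster} and the AM--GM inequality, all $a,b\in\R^W$ with $a\perp\one$ satisfy
\begin{equation}\label{eq:foster2}
2\ip{a+b}y\le a^T\Gamma a+\|b\|^2+\|y\|^2+\|u\|^2-\|Pu\|^2.
\end{equation}

\subsection{Mixing sets in Eulerian digraphs}

\begin{lemma}\label{lem:mix-directed}
Let $d\to\infty$, and let $D$ be a connected simple digraph whose in- and out-degrees all equal $d$. Then there is a network $(D,W)$ with $|W|=d$ and return matrix $R$ such that $R/|W|$ is mixing.
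\end{lemma}

\begin{proof}
Let $P$ be the adjacency matrix of $D$ divided by $d$. As $D$ is simple, $\|P\|_F^2=|V(D)|/d$. Lemma~\ref{lem:foster} gives a vertex $v$ with $\tr\Gamma_v\le1$. Let $W=C_v$, which is the in-neighbourhood of $v$. Connected Eulerian digraphs are strongly connected, so $(D,W)$ is a network. The matrix $Q=R/d$ is doubly stochastic, which gives (M1).

Let $u$ be the harmonic extension of $f\in\R^W$. Then $Pu$ equals $Qf$ on $W$ and equals $u$ elsewhere. Thus $\|u\|^2-\|Pu\|^2=\|f\|^2-\|Qf\|^2$, and \eqref{eq:foster2} gives (M3). Also, \eqref{eq:foster} gives $\|Q^Ta\|^2\le a^T\Gamma_va$ for $a\perp\one$. Summing over an orthonormal basis of $\one^\perp$ shows that $\|Q\|_F^2\le1+\tr\Gamma_v\le2$.
\end{proof}

\subsection{Mixing sets in undirected graphs}

This subsection is needed only for Theorem~\ref{thm:undirected}.

\begin{lemma}\label{lem:mix-undirected}
Let $d\to\infty$, and let $G$ be a connected simple graph whose degrees are even, are at most $d$, and satisfy $\sum_v(d-\deg(v))<d$. Then there are an orientation $D$ of $G$ and a network $(D,W)$, with $|W|=(1-o(1))d$ and return matrix $R$, such that $2R/|W|$ is mixing.
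\end{lemma}

\begin{proof}
Let $n=|V(G)|$. We have $n>d$, since otherwise $\sum_v(d-\deg(v))\ge n(d-n+1)\ge d$. Let $L$ be the Laplacian of $G$ and put $P=I-L/d$. This matrix satisfies the hypotheses of Lemma~\ref{lem:foster}, and $N(v)\subseteq C_v$ for all $v$.

For adjacent $x,s$, put $z_{xs}=(L^\dagger)^{1/2}(\one_s-\one_x)$, where $L^\dagger$ is the pseudoinverse. Then $\ip{z_{xs}}{L^{1/2}u}=u(s)-u(x)$ for all $u$, and the sum of $z_{xs}z_{xs}^T$ over the edges of $G$ is $I-\Pi$. Hence the numbers $\rho(x)=\sum_{s\in N(x)}\|z_{xs}\|^2$ sum to $2(n-1)$. It follows that the average over $v$ of
\[
\tr\Gamma_v+\frac{1}{10^4d}\sum_{x\in N(v)}\rho(x)
\]
is at most $1.0002$. Only $o(n)$ vertices have degree below $d-\sqrt d$, so this expression is at most $1.001$ for some $v$ of degree at least $d-\sqrt d$. Put $W=\{x\in N(v):\rho(x)\le\sqrt d\}$, and let $\Gamma$ be the restriction of $\Gamma_v$ to $W$. Then
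\[
\tr\Gamma\le1.001,\qquad\sum_{x\in W}\rho(x)=O(d),\qquad|W|=d-O(\sqrt d).
\]

Cut an Euler tour of $G$ at every visit to $W$, and direct each resulting trail independently and uniformly at random. Every outcome $D$ makes $(D,W)$ a network. Let $\xi_{xs}=1$ if the edge $xs$ is directed away from $x$, and $\xi_{xs}=-1$ otherwise. Let $B$ be the matrix with rows $\frac1d\sum_{s\in N(x)}\xi_{xs}z_{xs}^T$ for $x\in W$, and let $\Theta$ be the diagonal matrix with entries $2d^+(x)/d-1$ for $x\in W$.

\begin{claim}
Some outcome has $\|B\|=o(d^{-1/2})$, $\|B\|_F=O(d^{-1/2})$ and $\|\Theta\|_F=O(1)$.
\end{claim}

\begin{proof}
If the $j$th trail is $xs\dots s'x'$, put $B_j=\frac1d(\one_xz_{xs}^T-\one_{x'}z_{x's'}^T)$. Then $B=\sum_j\eps_jB_j$ for independent signs $\eps_j$. Each pair $(x,s)$ with $x\in W$ and $s\in N(x)$ occurs at exactly one end of one trail, so
\[
\sum_jB_jB_j^T\preceq\frac2{d^2}\diag(\rho(x))_{x\in W},\qquad\sum_jB_j^TB_j\preceq\frac4{d^2}I.
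\]
Taking the trace of the first inequality gives $\E\|B\|_F^2=O(1/d)$. The rows of all the $B_j$ lie in a common subspace of dimension at most $d^2$, so Theorem~\ref{thm:tropp} gives $\E\|B\|=O(d^{-3/4}\sqrt{\ln d})$. Finally, $d\,\Theta_{xx}=\sum_s\xi_{xs}-(d-\deg(x))$. Closed trails contribute nothing to $\sum_s\xi_{xs}$, so this is a sum of at most $d$ independent signs. Thus $\E\|\Theta\|_F^2\le2$. The claim follows from Markov's inequality.
\end{proof}

Fix such an outcome and put $Q=2R/d$. It suffices to show that $Q$ is mixing. Its row and column sums are $2d^+(x)/d$ and $2d^-(x)/d$. Hence $\|Q\|\le2$, and (M1) follows from $\|\Theta\|_F=O(1)$ and $\sum_x(d-\deg(x))<d$.

Let $u$ be the harmonic extension of $f\in\R^W$ in $(D,W)$, and let $y=Yf$ be the restriction of $Pu$ to $W$; this defines a matrix $Y$. In the identity
\[
u^TLu=\sum_xu(x)\Big(\deg(x)u(x)-2\sum_{e^-=x}u(e^+)\Big),
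\]
the terms with $x\notin W$ vanish. Therefore
\begin{equation}\label{eq:energy}
u^TLu\le d\big(\|f\|^2-\ip f{Qf}\big)\le3d\|f\|^2.
\end{equation}
Consequently
\begin{equation}\label{eq:loss}
\begin{split}
\|u\|^2-\|Pu\|^2&=\tfrac2d\,u^TLu-\|u-Pu\|^2\\
&\le2\|f\|^2-2\ip f{Qf}-\|f-y\|^2\\
&=\|f\|^2-\|y\|^2+2\ip f{y-Qf}.
\end{split}
\end{equation}
On the other hand, the definitions give
\begin{equation}\label{eq:difference}
Qf-y=BL^{1/2}u+\Theta f.
\end{equation}
For $f\in[-1,1]^W$, the claim and \eqref{eq:energy} show that $\|Qf-y\|=o(\sqrt d)$. Substituting this and \eqref{eq:loss} into \eqref{eq:foster2} yields (M3).

For (M2), note that $\|Q-Y\|_F\le\sqrt{3d}\,\|B\|_F+\|\Theta\|_F=O(1)$ by \eqref{eq:energy} and \eqref{eq:difference}. Since $\|u\|^2-\|Pu\|^2\le6\|f\|^2$, inequality \eqref{eq:foster} gives $\|Y^Ta\|^2\le6a^T\Gamma a$ for $a\perp\one$. So $\|(I-\Pi)Y\|_F^2\le6\tr\Gamma$, and hence $\|(I-\Pi)Q\|_F=O(1)$. Finally, $\|\Pi Q\|_F\le\|Q\|\le2$.
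\end{proof}

\section{Splitting off to a prescribed set}\label{sec:splitting}

The return matrix is essentially a Schur complement of the Laplacian. Martingales that follow Schur complements are used in Laplacian solvers, by Kyng and Sachdeva \cite{KS} and, for Eulerian digraphs, by Cohen et al.\ \cite{CKKPPRS}. The process below differs in that each step is a single split, so that its output is an immersion. Its error does not depend on the size of $D$.

\begin{lemma}\label{lem:split}
Let $(D,W)$ be a network with return matrix $R$. Suppose that $N=|W|$ is sufficiently large and that at most $2N^2$ edges have their tail in $W$. Then by splitting off and deleting we can obtain a multi-digraph on $W$ whose adjacency matrix $A$ has the following properties.
\begin{itemize}
\item $A$ has the same row and column sums as $R$.
\item $\|A-R\|_F\le3N$.
\item $|A(X,Y)-R(X,Y)|\le N^{5/3}$ for all $X,Y\subseteq W$.
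\end{itemize}
\end{lemma}

\begin{proof}
We change the network by one random split at a time. In the current network, let $E$ be the set of edges with tail in $W$, and let $S$ be the set of vertices outside $W$. For each vertex $s$, let $u(s)\in\R^W$ be the distribution of the first vertex of $W$ visited by the random walk from $s$. So $u$ is the harmonic extension of $x\mapsto\one_x$. For $e\in E$, put $h_e=u(e^+)$. Row $x$ of the current return matrix is $\sum_{e^-=x}h_e$.

As long as some $e\in E$ has its head $v$ in $S$, we split off $e$ with an edge $f$ leaving $v$. The new edge inherits the name $e$, and $v$ is deleted if it becomes isolated.

\begin{claim}\label{claim:step}
The edge $f$ can be chosen randomly so that the result is a network and the following holds. The vector $h_e$ changes by a random vector $\zeta$ with $\E\zeta=0$. Each other $h_{e'}$ changes by $-\gamma_{e'}\zeta$, where the $\gamma_{e'}$ are non-negative, do not depend on $f$, and sum to at most $1$.
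\end{claim}

\begin{proof}
If $d^+(v)=1$, the only possible split changes none of the vectors. So suppose that $d^+(v)\ge2$.

Let $L$ be the matrix indexed by $S$ obtained by subtracting the adjacency matrix of $S$ from the diagonal matrix of out-degrees. It is invertible if and only if every vertex of $S$ can reach $W$, and in that case its inverse is non-negative. Let $g=L^{-1}\one_v$, extended by zero on $W$. Thus
\[
\sum_{f^-=s}\big(g(s)-g(f^+)\big)=\one_v(s)\qquad\text{for }s\in S.
\]
Summing over $s$, and using that in- and out-degrees agree on $S$, gives
\begin{equation}\label{eq:g}
\sum_{e'\in E}g(e'^+)=1.
\end{equation}
In particular, $g(v)\le1$. For each edge $f$ leaving $v$, put $c_f=1-g(v)+g(f^+)$. These numbers are non-negative and sum to $d^+(v)-1$. Choose $f$ with probability $c_f/(d^+(v)-1)$.

The split replaces $L$ by $L-\one_v(\one_v-\one_{f^+})^T$, where $\one_{f^+}$ is read as $0$ if $f^+\in W$. This matrix has determinant $c_f\det L\ne0$, so we still have a network. Put $\xi=(u(f^+)-u(v))/c_f$. The function $s\mapsto u(s)-g(s)\xi$ agrees with $u$ on $W$ and is harmonic on $S\setminus\{v\}$. It is also harmonic at $v$ in the new network, since sums over the other edges $f'$ leaving $v$ satisfy
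\[
\sum_{f'\ne f}\big(u(v)-u(f'^+)\big)=c_f\xi,\qquad\sum_{f'\ne f}\big(g(v)-g(f'^+)\big)=c_f.
\]
It is therefore the new function $u$. So $h_e$ changes by
\[
\zeta=u(f^+)-g(f^+)\xi-u(v)=(1-g(v))\xi,
\]
and each other $h_{e'}$ changes by $-g(e'^+)\xi$.

If $g(v)=1$, then all these changes vanish by \eqref{eq:g}. Otherwise every $c_f$ is positive, so $\E\xi$ is a multiple of $\sum_{f^-=v}(u(f^+)-u(v))=0$. In this case take $\gamma_{e'}=g(e'^+)/(1-g(v))$; these sum to $1$ by \eqref{eq:g}.
\end{proof}

The process stops after at most $|E(D)|$ steps. At that point the return matrix is the adjacency matrix $A$ of the multi-digraph induced on $W$. Degrees in $W$ never change, so the first item holds.

By Claim~\ref{claim:step}, the return matrix and all the $h_e$ are martingales. A step changes the return matrix by $w\zeta^T$, where $w=\one_{e^-}-\sum_{e'\neq e}\gamma_{e'}\one_{e'^-}$ satisfies $\|w\|^2\le2$. Since martingale increments are orthogonal and each $h_e$ is always a probability vector,
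\[
\E\|A-R\|_F^2\le2\,\E\sum_{\text{steps}}\|\zeta\|^2\le2|E|\le4N^2.
\]
So the second item fails with probability at most $4/9$.

Now fix $X,Y\subseteq W$ and a real $\theta$ with $|\theta|\le1/20$. Write $h_e(Y)=\sum_{y\in Y}h_e(y)$, and put
\[
Z=\sum_{e^-\in X}h_e(Y),\qquad\Phi=\sum_{e\in E}h_e(Y)^2.
\]
Consider one step, conditioned on the past, and let $z=\zeta(Y)\in[-1,1]$. Then $Z$ changes by $\alpha z$ and $\Phi$ changes by at least $\beta z+z^2$, where $\alpha\in[-1,1]$ and $\beta\in[-2,2]$ are determined by the past. So $\theta Z-2\theta^2\Phi$ changes by at most $\Delta=\theta\alpha z-2\theta^2(\beta z+z^2)$. As $|\Delta|\le1.3|\theta z|$ and $\E z=0$,
\[
\E e^\Delta\le1+\E\Delta+\E\Delta^2\le1-2\theta^2\E z^2+1.69\,\theta^2\E z^2\le1.
\]
Thus $\exp(\theta Z-2\theta^2\Phi)$ is a supermartingale. Since $0\le\Phi\le2N^2$, we get
\[
\E\exp\big(\theta(A(X,Y)-R(X,Y))\big)\le\exp(4\theta^2N^2).
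\]
Take $\theta=\pm N^{-1/3}/8$. By Markov's inequality and a union bound, the third item fails with probability at most $2\cdot4^N\exp(-N^{4/3}/16)=o(1)$. Hence some outcome satisfies all three items.
\end{proof}

\section{Immersing a large complete digraph}\label{sec:clique}

Throughout this section, $\mu=1.139$ and $p=1/(1+\mu)=1/2.139$. Our goal is the following theorem.

\begin{theorem}\label{thm:dense}
Fix $\lambda\in\{1,\frac12\}$. Let $H$ be a multi-digraph on $N\to\infty$ vertices with adjacency matrix $A$, and suppose that $A/(\lambda N)$ is mixing. Then, for some $t=(p-o(1))N$, the following holds. If $\lambda=1$, then $H$ immerses $\dK_t$. If $\lambda=\frac12$, then the undirected multigraph underlying $H$ immerses $K_t$.
\end{theorem}

\subsection{Fractional routing}

We first show that a Frobenius norm bound suffices for routing uniform demands. The bound on $\|\ell^\circ\|_F$ in the proof is the non-symmetric form of an inequality for distance covariance; see Lyons \cite{Lyons}.

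\begin{lemma}\label{lem:flow}
Let $C=c\Pi+M$ be a non-negative $k\times k$ matrix, where $M\one=M^T\one=0$ and $\|M\|_F\le c-1$. Then, in the complete digraph on $[k]$ with edge capacities $C_{ij}$, one can simultaneously send $1/k$ units of flow from each vertex to each other vertex.
\end{lemma}

\begin{proof}
We use the entrywise inner product of matrices. By linear programming duality, it suffices to show that $\ip C\ell\ge\ip\Pi\ell$ for every non-negative matrix $\ell$ with zero diagonal that satisfies $\ell_{ij}\le\ell_{ih}+\ell_{hj}$ for all $i,h,j$. Let $\bar\ell$ be the average entry of $\ell$, so that $\ip\Pi\ell=k\bar\ell$. Put $\ell^\circ=(I-\Pi)\ell(I-\Pi)$. By the triangle inequality,
\[
\ell^\circ_{ij}=\ell_{ij}-\frac1k\sum_h(\ell_{ih}+\ell_{hj})+\bar\ell\le\bar\ell.
\]
As $\ell$ is non-negative, $\|\ell^\circ\|_F^2=\ip\ell{\ell^\circ}\le(k\bar\ell)^2$. Hence
\[
\ip C\ell=ck\bar\ell+\ip M{\ell^\circ}\ge ck\bar\ell-(c-1)k\bar\ell=\ip\Pi\ell.\qedhere
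\]
\end{proof}

Rounding a flow will require all its walks to have length at least two. To arrange this, we divide each $i\in[k]$ into a terminal part $T_i$ of size $\nu(T_i)=1$ and a spare part $S_i$ of size $\nu(S_i)=\mu$. We consider weighted walks in the complete digraph, with loops, on these $2k$ symbols. The \emph{load} of an edge is the total weight of the walks that use it, counted with multiplicity.

\begin{lemma}\label{lem:walks}
Let $\bar Q$ be a doubly stochastic $k\times k$ matrix. Suppose that the singular values of $K=\bar Q-\Pi$ are less than $1$ and satisfy $\sum_i\sigma_i^2/(1-\sigma_i^2)\le1.001$. Then there is a finite family of positively weighted walks with the following properties.
\begin{itemize}
\item Each walk has length at least two and goes from some $T_i$ to some $T_j$ with $j\neq i$.
\item For all $i\ne j$, the walks from $T_i$ to $T_j$ have total weight $1/k$.
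\item For all $i,j$, each edge $UU'$ with $U\in\{T_i,S_i\}$ and $U'\in\{T_j,S_j\}$ has load at most $\nu(U)\nu(U')\bar Q_{ij}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|K\|^2\le1.001/2.001<0.501$, so $\|K\|<0.708$. Since $\sigma^2(1-\sigma^2)\le1/4$ for all $\sigma$,
\[
\|K^2\|_F^2=\ip{K^TK}{KK^T}\le\sum_i\sigma_i^4\le\frac14\sum_i\frac{\sigma_i^2}{1-\sigma_i^2}<0.501^2.
\]
Put $c_2=\frac12$, $c_3=2\mu-\mu^2\in(0,0.981)$ and $c_4=\mu^2-\mu\in(0,0.159)$. These sum to $1.639$, and $\bar Q^r=\Pi+K^r$ for $r\ge1$. Hence the matrix $C=c_2\bar Q^2+c_3\bar Q^3+c_4\bar Q^4$ satisfies
\[
\|C-1.639\,\Pi\|_F\le0.501\,(0.5+0.981\cdot0.708+0.159\cdot0.501)<0.639.
\]
So Lemma~\ref{lem:flow} applies to $C$.

Call a walk a \emph{segment} if its symbols follow one of the patterns $TTT$, $TSST$ and $TSSST$. Give the segment with indices $i_0,\dots,i_r$ the weight $c_r\bar Q_{i_0i_1}\cdots\bar Q_{i_{r-1}i_r}$. The segments from $T_i$ to $T_j$ have total weight $C_{ij}$. As $\bar Q$ is doubly stochastic, the segments put load
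\begin{itemize}
\item $2c_2\bar Q_{ij}=\bar Q_{ij}$ on $T_iT_j$,
\item $(c_3+c_4)\bar Q_{ij}=\mu\bar Q_{ij}$ on each of $T_iS_j$ and $S_iT_j$,
\item $(c_3+2c_4)\bar Q_{ij}=\mu^2\bar Q_{ij}$ on $S_iS_j$.
\end{itemize}
Decompose the flow from Lemma~\ref{lem:flow} into paths. Replace each edge $ij$ of each path by the segments from $T_i$ to $T_j$, in proportion to their weights. No segment is used beyond its weight, so the resulting family is as required.
\end{proof}

\subsection{From flows to edge-disjoint paths}

We round the flow by combining regularity with a hypergraph matching theorem, following the method of Haxell and R\"odl \cite{HR}.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Suppose that, for some $c>0$, the conclusion fails for $t=\lceil(p-c)N\rceil$ along a subsequence. We work within this subsequence and pass to further subsequences freely. Fix $\eta>0$ small in terms of $c$. The constants in terms $O(\eta)$ below are absolute.

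By (M2), there is a constant $\Lambda$ such that the entries of $A$ exceeding $\Lambda$ sum to at most $\eta^2N^2$. Replace these entries by zero to get a matrix $A'$ and a subdigraph $H'$ of $H$. Fix $\eps>0$ small in terms of $\eta$ and $\Lambda$. Apply Lemma~\ref{lem:regularity} to $A'$, obtaining parts $V_1,\dots,V_k$ and densities $\delta_{ij}$. We may assume that $k$ is constant and, with $\Gamma$ as in (M3), that the limits
\[
\bar Q_{ij}=\lim\frac{k\,A(V_i,V_j)}{\lambda N^2},\qquad\bar\Gamma_{ij}=\lim\frac{k\,\Gamma(V_i,V_j)}N
\]
exist.

\begin{claim}
The matrix $\bar Q$ satisfies the hypotheses of Lemma~\ref{lem:walks}.
\end{claim}

\begin{proof}
It is doubly stochastic by (M1). The normalised indicator vectors of the parts are orthonormal, so $\bar\Gamma$ is positive semidefinite with trace at most $1.001$. Given $a,b,f\in[-\frac12,\frac12]^k$ with $a\perp\one$, apply (M3) to the vector equal to $a_iN/(k|V_i|)$ on $V_i$ and to the vectors obtained likewise from $b$ and $f$. Multiplying by $k/N$ and taking limits gives
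\[
2\ip{a+b}{\bar Qf}\le a^T\bar\Gamma a+\|b\|^2+\|f\|^2.
\]
By homogeneity, this holds for all $a,b,f\in\R^k$ with $a\perp\one$.

Let $\sigma>0$ be a singular value of $\bar Q-\Pi$, with left and right unit singular vectors $\varphi$ and $\psi$. Both are orthogonal to $\one$. Take $a=x\varphi$, $b=\sigma\varphi$ and $f=\psi$. Then $2\sigma x\le x^2\varphi^T\bar\Gamma\varphi+1-\sigma^2$ for all real $x$. Hence $\sigma<1$ and $\sigma^2/(1-\sigma^2)\le\varphi^T\bar\Gamma\varphi$. Summing over a singular value decomposition proves the claim.
\end{proof}

Divide each $V_i$ into a set $T_i$ of size $\lfloor p|V_i|\rfloor$ and its complement $S_i$, and put $T=\bigcup_iT_i$. Each of these $2k$ sets $U$ has size $(\nu(U)+o(1))pN/k$. Take the walks given by Lemma~\ref{lem:walks}, and call them \emph{routes}. Multiply their weights by $(1-2\eta)\lambda p^2N^2/k$, and write $w(\omega)$ for the new weight of a route $\omega$. The total load is at most $N^2$. The four edges from $\{T_i,S_i\}$ to $\{T_j,S_j\}$ have combined load at most $A(V_i,V_j)+o(N^2)$.

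Call $(i,j)$ \emph{good} if it is $\eps$-regular, $\delta_{ij}\ge\eta$, and $A'(V_i,V_j)\ge(1-\eta)A(V_i,V_j)$. The sum of $A(V_i,V_j)$ over all other pairs is at most $4\eta N^2$. Discard the routes that use a pair which is not good, and those of length more than $1/\eta$. The remaining routes have total weight $(\lambda p^2-O(\eta))N^2$. For large $N$, they also have the following properties.
\begin{itemize}
\item[(a)] If $U\subseteq V_i$ and $U'\subseteq V_j$, the load of $UU'$ is at most $\delta_{ij}|U||U'|$.
\item[(b)] The routes from $T_i$ to $T_j$ have total weight at most $\lambda|T_i||T_j|$.
\end{itemize}

Consider a remaining route $\omega=U_0\dots U_r$, and let $\delta_1,\dots,\delta_r$ be the densities of the good pairs that it uses. To each walk in $H'$ that visits $U_0,\dots,U_r$ in turn, regarded as a sequence of $r$ edges, give the weight
\[
\frac{w(\omega)}{|U_0|\cdots|U_r|\,\delta_1\cdots\delta_r}=O(N^{1-r}).
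\]
A \emph{demand} is a pair of distinct vertices of $T$, ordered if $\lambda=1$ and unordered if $\lambda=\frac12$. Each weighted walk \emph{covers} its edges, with multiplicity, and the demand formed by its ends. The \emph{excess} of an edge or demand is the amount, if any, by which the weight covering it exceeds $1$.

\begin{claim}
The weighted walks in $H'$ have total weight $(\lambda p^2-O(\eta))N^2$, and the excesses sum to at most $\eta N^2$.
\end{claim}

\begin{proof}
Fix a route $\omega$ as above. Choose $x_i\in U_i$ independently and uniformly, and put $F_i=A'_{x_{i-1}x_i}/\delta_i\le\Lambda/\eta$. For random variables $X,X'$, write $X\approx X'$ if $\E|X-X'|\le C\eps$ for a constant $C$ depending only on $\eta$ and $\Lambda$. Regularity implies that
\begin{equation}\label{eq:reg}
\E[F_i\,\phi(x_{i-1})\mid x_i]\approx\E\phi(x_{i-1}),\qquad\E[F_i\,\phi(x_i)\mid x_{i-1}]\approx\E\phi(x_i)
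\end{equation}
for every function $\phi$ bounded in terms of $\eta$ and $\Lambda$. By induction, for $0\le i\le j\le r$,
\[
\E[F_{i+1}\cdots F_j\mid x_i]\approx1\qquad\text{and}\qquad\E[F_{i+1}\cdots F_j\mid x_j]\approx1.
\]
Since $r\ge2$, we may also fix $x_0$ and apply \eqref{eq:reg} with $i=r$ and $\phi(x_{r-1})=\E[F_1\cdots F_{r-1}\mid x_0,x_{r-1}]$. This gives
\[
\E[F_1\cdots F_r\mid x_0,x_r]\approx\E[F_1\cdots F_{r-1}\mid x_0]\approx1.
\]

Among the walks arising from $\omega$, those whose $i$th edge is a given edge from $x_{i-1}$ to $x_i$ have total weight
\[
\frac{w(\omega)}{\delta_i|U_{i-1}||U_i|}\;\E[F_1\cdots F_{i-1}\mid x_{i-1}]\;\E[F_{i+1}\cdots F_r\mid x_i].
\]
Those from $x_0$ to $x_r$ have total weight
\[
\frac{w(\omega)}{|U_0||U_r|}\;\E[F_1\cdots F_r\mid x_0,x_r].
\]
If all these conditional expectations were equal to $1$, then by (a) and (b) there would be no excess, and the walks arising from $\omega$ would have total weight $w(\omega)$. By the estimates above, the absolute errors due to $\omega$, summed over all positions, edges and demands, are at most $C'\eps\,w(\omega)$, where $C'$ depends only on $\eta$ and $\Lambda$. Summing over $\omega$ proves the claim, by the choice of $\eps$.
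\end{proof}

Discard the walks that repeat a vertex; their total weight is $O(N)$. Then lower the remaining weights until there is no excess, losing at most $\eta N^2$. Consider the hypergraph whose vertices are the edges of $H'$ and the demands, and whose hyperedges are the sets covered by the weighted paths. We have constructed a fractional matching in it of total weight $(\lambda p^2-O(\eta))N^2$.

A path of length $r$ together with its demand forms a cycle of length $r+1\ge3$. So any two elements of a hyperedge determine at least three vertices of its path. For each route of length $r$, two given elements therefore lie in $O(N^{r-2})$ hyperedges, each of weight $O(N^{1-r})$. The number of routes does not depend on $N$, so the hyperedges containing two given elements have total weight $O(1/N)$.

Theorem~\ref{thm:kahn} now gives a matching of size $(\lambda p^2-O(\eta))N^2$. This is a family of edge-disjoint paths in $H$ serving distinct demands. There are $(\lambda p^2+o(1))N^2$ demands in all. We have thus immersed a simple digraph (if $\lambda=1$) or graph (if $\lambda=\frac12$) on $T$ with $O(\eta)N^2$ non-edges. By Lemma~\ref{lem:clean}, it immerses a complete (di)graph on $(p-O(\sqrt\eta))N$ vertices. For small $\eta$ this is a contradiction.
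\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:undirected}}\label{sec:proofs}

We first note that, in Lemma~\ref{lem:split}, if $R/(\lambda N)$ is mixing then so is $A/(\lambda N)$. The first two items of that lemma transfer (M1) and (M2). The third transfers (M3), because it gives $|\ip{a+b}{(A-R)f}|\le8N^{5/3}$ for all $a,b,f\in[-1,1]^W$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a sequence of counterexamples with $t\to\infty$, and put $d=\lceil2.14t\rceil$. By Lemma~\ref{lem:regular}, and by passing to a component, we may assume that they are connected and have all in- and out-degrees equal to $d$. Lemmas~\ref{lem:mix-directed} and~\ref{lem:split} produce multi-digraphs on $N=d$ vertices to which Theorem~\ref{thm:dense} applies with $\lambda=1$. So the counterexamples immerse complete digraphs on $(1-o(1))d/2.139$ vertices. This exceeds $t$ when $t$ is large, a contradiction.
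\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undirected}]
Suppose that there is a sequence of counterexamples to the first statement with $t\to\infty$. Let $d$ be the largest even integer with $d+6\le2.14t$, so $d\ge2t+12$ for large $t$. By Lemma~\ref{lem:even}, there is a non-empty simple graph $G$ that does not immerse $K_t$, has only even degrees, and satisfies $\sum_v\max\{0,d-\deg(v)\}<d$. Choose $G$ with as few edges as possible; we may take it to be connected.

A vertex of degree at least $d+2$ would have two non-adjacent neighbours, as $K_t\not\subseteq G$. Splitting off the edges to these neighbours would contradict minimality. So $G$ has maximum degree at most $d$. Lemmas~\ref{lem:mix-undirected} and~\ref{lem:split} now produce multi-digraphs on $N=(1-o(1))d$ vertices to which Theorem~\ref{thm:dense} applies with $\lambda=\frac12$. Hence $G$ immerses a complete graph on $(1-o(1))d/2.139>t$ vertices, a contradiction.

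The second statement follows because a graph with chromatic number $\chi$ has a subgraph with minimum degree at least $\chi-1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Like Seymour's example (see \cite{DDFMMS}), our graph is so dense that almost every edge at a terminal has a forced role in an immersion. The obstruction in Seymour's example is parity. Ours is a failure of Hall's condition by a linear amount.

Let $r\ge1$, $h=100r$ and $m=300h$. Take six disjoint \emph{sides} $A_1,A_2,A_3,B_1,B_2,B_3$ of size $m$, each divided into three numbered thirds. Take six further disjoint sets $A_1',A_2',A_3',B_1',B_2',B_3'$ of size $h$, whose elements we call \emph{hubs}. Define a graph $F$ by including, for all $i,j\in[3]$, all edges
\begin{itemize}
\item between $A_i$ and $B_i$, and between $A_j'$ and $B_j'$,
\item between $A_j'$ and the $j$th third of $A_i$,
\item between $B_j'$ and the $j$th third of $B_i$.
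\end{itemize}
We write $A_i^*=B_i$ and $B_i^*=A_i$. The graph $F$ has $6(m+h)$ vertices and is $(m+h)$-regular. Its complement $G$ is therefore regular of degree $150500r-1$. Let $D$ be the simple Eulerian digraph obtained by replacing each edge of $G$ by two opposite edges.

\begin{lemma}\label{lem:lower}
The digraph $D$ does not immerse $\dK_t$ for $t=150499r$.
\end{lemma}

\begin{proof}
Suppose that it does. Let $T$ be the set of terminals and let $S$ be its complement, so $|S|=m+h+r$. Call a path of the immersion \emph{clean} if its ends are adjacent in $F$ and its interior lies in $S$. A clean path has length at least two.

Every terminal has out-degree $t-1+r$ and starts $t-1$ paths. So at most $rt$ paths have a terminal in their interior. Moreover, each $x\in T$ has exactly $|N_F(x)\cap T|+r$ out-neighbours in $S$. Hence all but at most $2rt\le0.12hm$ of the edges from $T$ to $S$ are first edges of clean paths; call the other edges from $T$ to $S$ \emph{exceptional}. By symmetry, all but at most $0.12hm$ of the edges from $S$ to $T$ are last edges of clean paths.

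\begin{claim}
Some side contains at most $21h$ terminals.
\end{claim}

\begin{proof}
For a side $X$ write $s_X=|S\cap X|$, and let $\Sigma=\sum_Xs_X(m-s_X)$. This is the number of edges from $T$ to $S$ that lie inside a side. At most $6hm$ clean paths go from a side to a hub. So at least $\Sigma-6.12hm$ clean paths begin with an edge inside some side $X$ and end in $X^*$. On each of them, mark the first edge that leaves $X$. There are no edges from $X$ to $X^*$, so both ends of the marked edge are in $S$.

Symmetrically, at least $\Sigma-6.12hm$ clean paths finish with an edge inside some side $X^*$ and begin in $X$. On each of them, mark the last edge that enters $X^*$; again both its ends are in $S$. No edge is marked twice, since it would then go from a side $X$ to $X^*$. No marked edge lies inside a side. Counting the possible marked edges by their tails gives
\[
2(\Sigma-6.12hm)\le\sum_Xs_X(|S|-s_X)+6h|S|\le\Sigma+(7h+r)|S|\le\Sigma+7.1hm.
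\]
Thus $\Sigma\le20hm$. As $\sum_Xs_X\ge m-5h$, some side has $m-s_X\le20hm/(m-5h)\le21h$.
\end{proof}

By symmetry, assume that $|T\cap A_1|\le21h$. Then $h\le|S\setminus A_1|\le23h$. So some $s\in S\setminus A_1$ is the head of at most $0.12m=36h$ exceptional edges. Define sets $I$ and $J$ according to the position of $s$:
\[
\begin{array}{l|l|l}
\text{position of }s&I&J\\\hline
B_1&B_1&\varnothing\\
\text{a side }X\notin\{A_1,B_1\}&B_1\cup X&\varnothing\\
A_1'\cup A_2'\cup A_3'&B_1\cup B_2\cup B_3&(A_2\cup A_3)\setminus N_F(s)\\
B_1'\cup B_2'\cup B_3'&(B_1\setminus N_F(s))\cup A_2\cup A_3&(B_2\cup B_3)\setminus N_F(s)
\end{array}
\]
In each case $I$ is disjoint from $A_1\cup N_F(s)$, and every $F$-neighbour of a vertex of $I$ is a hub or lies in $J\cup A_1\cup N_F(s)$. The four values of $|I|-|J|$ are $m$, $2m$, $5m/3$ and $4m/3$. In the first case $|S\setminus N_F(s)|\le23h$, and in every case $|S|<m+2h$. Hence
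\begin{equation}\label{eq:hall}
|I|-|J|-|S\setminus N_F(s)|\ge m/3-2h=98h.
\end{equation}

At least $|I|-23h$ vertices of $I$ are terminals, and each of them sends an edge to $s$. So at least $|I|-59h$ clean paths start in $I$ and have $s$ as their second vertex. Their third vertices are distinct, by edge-disjointness, and lie outside $N_F(s)$. Each of these third vertices is either in $S$ or is the end of its path. In the latter case it is a hub or lies in $J\cup(T\cap A_1)$. Therefore
\[
|I|-59h\le|S\setminus N_F(s)|+6h+|J|+21h.
\]
So the left-hand side of \eqref{eq:hall} is at most $86h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Given a large $t$, take $r=\lfloor t/150499\rfloor$. Then $150500r-1\ge(1+10^{-6})t$, and $D$ does not immerse $\dK_t$ by Lemma~\ref{lem:lower}. Nor does $G$ immerse $K_t$, since traversing each path of such an immersion in both directions would give an immersion of $\dK_t$ in $D$.
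\end{proof}

\section{Concluding remarks}

Let $\delta(t)$ be the least minimum out-degree that forces an immersion of $\dK_t$ in a simple Eulerian digraph. We have shown that $1+10^{-6}\le\delta(t)/t\le2.14$ for large $t$, and that the same holds for the undirected analogue. We do not expect either constant to be sharp.

\begin{question}
Does $\delta(t)/t$ converge, and if so, to what? Is the answer the same for undirected graphs?
\end{question}

The graph $G$ of Section~\ref{sec:lower} does not contradict the colouring conjecture of \cite{AL,LM}. Its complement has a perfect matching, so its chromatic number is at most $3(m+h)$, which is about $3t/5$.

Finally, our paths may pass through terminals, whereas the bound $11t+7$ of \cite{DY} holds for \emph{strong} immersions, in which this is forbidden.

\begin{question}
Do Theorems~\ref{thm:main} and~\ref{thm:undirected} hold for strong immersions?
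\end{question}

\begin{thebibliography}{99}

\bibitem{AL} F. N. Abu-Khzam and M. A. Langston, \emph{Graph coloring and the immersion order}, Computing and Combinatorics (COCOON 2003), Lecture Notes in Comput. Sci. 2697, Springer, 2003, 394--403.

\bibitem{AS} N. Alon and A. Shapira, \emph{Testing subgraphs in directed graphs}, J. Comput. System Sci. \textbf{69} (2004), 354--382.

\bibitem{CKKPPRS} M. B. Cohen, J. Kelner, R. Kyng, J. Peebles, R. Peng, A. B. Rao and A. Sidford, \emph{Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations}, Proc. FOCS 2018, 898--909.

\bibitem{CH} K. L. Collins and M. E. Heenehan, \emph{Constructing graphs with no immersion of large complete graphs}, J. Graph Theory \textbf{77} (2014), 1--18.

\bibitem{DDFMMS} M. DeVos, Z. Dvo\v{r}\'ak, J. Fox, J. McDonald, B. Mohar and D. Scheide, \emph{A minimum degree condition forcing complete graph immersion}, Combinatorica \textbf{34} (2014), 279--298.

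\bibitem{DMMS} M. DeVos, J. McDonald, B. Mohar and D. Scheide, \emph{Immersing complete digraphs}, European J. Combin. \textbf{33} (2012), 1294--1302; arXiv:1109.3741.

\bibitem{DY} Z. Dvo\v{r}\'ak and L. Yepremyan, \emph{Complete graph immersions and minimum degree}, J. Graph Theory \textbf{88} (2018), 211--221; arXiv:1512.00513.

\bibitem{Foster} R. M. Foster, \emph{The average impedance of an electrical network}, Reissner Anniversary Volume, J. W. Edwards, Ann Arbor, 1949, 333--340.

\bibitem{GLW} G. Gauthier, T.-N. Le and P. Wollan, \emph{Forcing clique immersions through chromatic number}, European J. Combin. \textbf{81} (2019), 98--118.

\bibitem{GL} A. Gir\~ao and S. Letzter, \emph{Immersion of complete digraphs in Eulerian digraphs}, arXiv:2108.13959.

\bibitem{HR} P. E. Haxell and V. R\"odl, \emph{Integer and fractional packings in dense graphs}, Combinatorica \textbf{21} (2001), 13--38.

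\bibitem{Kahn} J. Kahn, \emph{A linear programming perspective on the Frankl--R\"odl--Pippenger theorem}, Random Structures Algorithms \textbf{8} (1996), 149--157.

\bibitem{KS} R. Kyng and S. Sachdeva, \emph{Approximate Gaussian elimination for Laplacians: fast, sparse, and simple}, Proc. FOCS 2016, 573--582.

\bibitem{LM} F. Lescure and H. Meyniel, \emph{On a problem upon configurations contained in graphs with given chromatic number}, Ann. Discrete Math. \textbf{41} (1989), 325--331.

\bibitem{LWY} H. Liu, G. Wang and D. Yang, \emph{Clique immersion in graphs without fixed bipartite graph}, arXiv:2011.10961.

\bibitem{Lyons} R. Lyons, \emph{Distance covariance in metric spaces}, Ann. Probab. \textbf{41} (2013), 3284--3305.

\bibitem{Sz} E. Szemer\'edi, \emph{Regular partitions of graphs}, Probl\`emes combinatoires et th\'eorie des graphes, Colloq. Internat. CNRS 260, Paris, 1978, 399--401.

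\bibitem{Tropp} J. A. Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. \textbf{8} (2015), 1--230.

\end{thebibliography}

\end{document}
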